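# The $hp$-FEM does not suffer from the pollution effect for subanalytic scatterers, even with cusps and exponentially small features

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $hp$-FEM for Helmholtz scattering with wavenumber $k$ in dimension $d\ge2$, truncated by a perfectly matched layer. The scatterer is any combination of sound-soft, sound-hard and penetrable obstacles with subanalytic boundaries and piecewise-smooth coefficients. Curved edges, vertices, cusps, screens and touching obstacles are all allowed. We construct geometrically graded meshes on which the Galerkin solution is quasioptimal with $O(k^d)$ unknowns whenever the solution operator is polynomially bounded in $k$. The constants are uniform over subanalytic families of scatterers. In particular, the scatterer may depend on $k$ and have gaps, layers or apertures as small as $e^{-k/\log k}$. The earlier results of this type require fixed disjoint boundaries of Gevrey class, or a fixed polygon in the plane.

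## 1 Introduction

### 1.1 The scattering problem and its truncation

Let $d\ge2$, let $\Omega\subset\mathbb R^d$ be bounded and open, and let $\Gamma_D\subset\partial\Omega$ be closed. Let $\mathcal H$ be the closure in $H^1(\Omega)$ of the functions that vanish near $\Gamma_D$. For $k\ge1$ we give $\mathcal H$ the norm $\|v\|_{H^1_k}^2=k^{-2}\|\nabla v\|_{L^2}^2+\|v\|_{L^2}^2$. We seek $u\in\mathcal H$ such that
$$a_k(u,v):=\int_\Omega k^{-2}A\nabla u\cdot\nabla\bar v-nu\bar v=\int_\Omega f\bar v\qquad\text{for all }v\in\mathcal H. \tag{1.1}$$
The coefficients are bounded and complex, and
$$\operatorname{Re}(A\xi\cdot\bar\xi)\ge c|\xi|^2\qquad\text{for all }\xi\in\mathbb C^d. \tag{1.2}$$

In the motivating example, $\Omega$ is the part of a truncation domain outside the impenetrable obstacles. The set $\Gamma_D$ consists of the sound-soft boundary and the truncation boundary, and the rest of $\partial\Omega$ is sound-hard. The coefficients jump across the boundaries of penetrable obstacles. They are complex in a perfectly matched layer (PML), written in divergence form as in [GLSW].

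If (1.1) is uniquely solvable for all $f\in\mathcal H^*$, we write $\mathcal R$ for the solution operator and set $\rho(k)=\|\mathcal R\|_{L^2\to L^2}$. Otherwise $\rho(k)=\infty$.

### 1.2 Subanalytic regularity assumptions

**Definition 1.1 (Definable).** A set is *definable* if it is globally subanalytic [DM]. A function is definable if its graph is.

Semialgebraic sets are definable. So are bounded sets described by finitely many inequalities between functions analytic near their closure. The class is stable under Boolean operations, closures and projections. It therefore contains every solid built from trimmed rational spline patches.

**Definition 1.2 (Subanalytic family of scatterers).** Let $\mathcal M$ be a definable set of parameters. A *subanalytic family* consists of data $(\Omega,\Gamma_D,A,n)$ depending on $\mu\in\mathcal M$ as follows.

- The sets $\{(\mu,x):x\in\Omega_\mu\}$ and $\{(\mu,x):x\in\Gamma_{D,\mu}\}$ are definable, and all $\Omega_\mu$ lie in one ball.
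- The function $n$ and the entries of $A$ are finite sums
$$\sum_iF_i(x)\,G_i(\mu,x),\qquad F_i\in C_c^\infty(\mathbb R^d),\quad G_i\text{ bounded and definable}. \tag{1.3}$$
- The constant in (1.2) is independent of $\mu$.

A single scatterer is the case where $\mathcal M$ is a point. Indicator functions $G_i$ give piecewise-smooth coefficients. We impose no Lipschitz, cone or transversality condition.

### 1.3 The finite element method on a graded grid

**Definition 1.3 (Lipschitz grid).** For $1\le j\le d$, let $\xi^j_0\le\dots\le\xi^j_{m_j}$ be definable Lipschitz functions of $x_{<j}=(x_1,\dots,x_{j-1})$. Put $\ell^j_i=\xi^j_{i+1}-\xi^j_i$ and $Q=\prod_j[0,m_j]$. Define $\Psi:Q\to\mathbb R^d$, $y\mapsto x$, recursively by
$$x_j=\xi^j_i(x_{<j})+(y_j-i)\,\ell^j_i(x_{<j})\qquad\text{for }i\le y_j\le i+1.$$
A *cell* is the image of a product of integer points and open unit intervals. A *wall of level $j$* is a set $\{x_j=\xi^j_i\}$. These data form a *Lipschitz grid* if, on each cell, each $\ell^j_i$ is either positive or identically zero.

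By induction on $j$, the cells partition $\Psi(Q)$, and the closure of a cell is a union of cells. A cell $S$ is parametrised by $y_T=(y_j)_{j\in T}$, where $T$ is the set of levels at which $S$ lies on no wall. In particular, each open cell is the homeomorphic image of an open unit cube.

Theorem 2.2 attaches to each member of a subanalytic family a bi-Lipschitz map $H:\mathbb R^d\to\mathbb R^d$ and a Lipschitz grid such that $H^{-1}(\Omega)$ is a union of cells. These depend only on $\Omega$, $\Gamma_D$ and the $G_i$, and the number of cells is bounded independently of $\mu$.

Given a mesh width $h>0$, a small grading parameter $\kappa>0$ and a small cut-off $\delta>0$, let
$$\sigma(y)=\frac yh+\frac1\kappa\log\frac y{1-y},\qquad 0<y<1.$$
We mesh $[0,1]$ using as nodes $0$, $1$, and the points of $[\delta,1-\delta]$ where $\sigma$ is an integer. The two end intervals have length about $\delta$, and the others have length about $\min\{h,\kappa y(1-y)\}$. We put the product mesh on each unit cube that parametrises an open cell in $H^{-1}(\Omega)$, and define
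$$V^p_{\mathcal T}=\{v\in\mathcal H:\ v\circ H\circ\Psi\text{ is, on each box of the mesh, a polynomial of degree}\le p\text{ in each variable}\}.$$
Then
$$\dim V^p_{\mathcal T}\le C\Big(\frac ph+\frac p\kappa\log\frac1\delta\Big)^d. \tag{1.4}$$
A *Galerkin approximation* of $u\in\mathcal H$ is a $u_h\in V^p_{\mathcal T}$ with $a_k(u-u_h,w)=0$ for all $w\in V^p_{\mathcal T}$.

### 1.4 Statement of the main result

**Theorem 1.4 (Quasioptimality, uniformly in $k$ and in the scatterer).** *Fix a subanalytic family and $M,\varepsilon>0$. There are a definable function $r_*:\mathcal M\to(0,1]$ and positive constants $\kappa_0,C_0,C,C_{\rm qo}$ with the following property. Let $\mu\in\mathcal M$ and $k\ge1$ satisfy*
$$\rho(k)\le Mk^M. \tag{1.5}$$
*Suppose that $0<\kappa\le\kappa_0$ and*
$$\frac{hk}p\le\kappa,\qquad 1+\varepsilon\log k\le p\le2\sqrt k,\qquad \delta\le\Big(\frac{\kappa\,r_*(\mu)}k\Big)^{C_0}. \tag{1.6}$$
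*Then every $u\in\mathcal H$ has a unique Galerkin approximation, and*
$$\|u-u_h\|_{H^1_k}\le C_{\rm qo}\min_{w\in V^p_{\mathcal T}}\|u-w\|_{H^1_k}.$$
*If $u=\mathcal Rf$ with $f\in L^2(\Omega)$, then also $\|u-u_h\|_{H^1_k}\le C\kappa^{1/2}\|f\|_{L^2}$.*

**Remark 1.5 (The number of unknowns).** Take $\varepsilon=\frac12$, $p=\lceil1+\frac12\log k\rceil$, $\kappa=\kappa_0$, and the largest $h$ and $\delta$ allowed by (1.6). By (1.4),
$$\dim V^p_{\mathcal T}\le C\big(k+\log(2k)\log(2k/r_*(\mu))\big)^d.$$
This is $O(k^d)$ for a fixed scatterer.

Now let $\mu\in(0,1)$ be, for example, the width of a gap or aperture, the thickness of a coating, or a radius of curvature. By definability, there is $\mu_0>0$ such that $r_*(\mu)\ge\mu^C$ for $\mu\le\mu_0$. The dimension is therefore $O(k^d)$ uniformly for $e^{-k/\log k}\le\mu\le\mu_0$.

**Remark 1.6 (The bound on the solution operator).** Suppose that the scatterer is fixed and the PML is radial. Suppose also that, outside the PML, $A$ is real symmetric and $n\ge c>0$. The scatterer is then a black box in the sense of [LSW]; the polynomial eigenvalue count needed there follows from Lemma C.1 by the usual heat-kernel bound. Hence (1.5) holds, for some $M$, outside a set of frequencies of arbitrarily small measure. This follows from [LSW] and [GLS, Theorem 1.6], as in [GMS, Remark 1.7]. For $k$-dependent scatterers, (1.5) is a hypothesis.

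If $A$ and $n$ are themselves definable, Theorem 5.1 needs neither (1.5) nor $p\le 2\sqrt k$. It then gives quasioptimality with $O(k^d)$ unknowns whenever $\rho(k)$ and $1/r_*$ are at most $e^{\sqrt k}$.

**Remark 1.7 (Smooth geometries).** Pulling back by a fixed $C^\infty$ diffeomorphism preserves the form (1.3). The theorem therefore covers smooth deformations of subanalytic scatterers, with the element maps deformed accordingly. Any finite union of disjoint smooth closed hypersurfaces is such a deformation of an analytic one. So the scatterers of [GMS] are included.

### 1.5 Discussion of Theorem 1.4

**The context and novelty of Theorem 1.4.** With a fixed polynomial degree, a fixed number of points per wavelength does not maintain accuracy as $k\to\infty$. This is the pollution effect [BS]. Melenk and Sauter [MS1, MS2] proved that taking $p\sim\log k$ removes it for analytic boundaries and constant coefficients. Their result was extended to variable coefficients in [GLSW, BCM], to Gevrey boundaries by Galkowski, Meliani and Spence [GMS], and to Cartesian PMLs in [G]. In these papers the obstacles and interfaces are smooth, disjoint and fixed.

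For nonsmooth obstacles, the published results known to us concern a fixed planar polygon with constant coefficients [MS2, EM]. They use weighted analytic regularity in the sense of Babuška and Guo [BG]. Its three-dimensional counterpart [CDN] treats straight polyhedra and is not explicit in $k$.

Theorem 1.4 goes beyond these results in three ways.

1. The boundaries may have any subanalytic singularity, in any dimension.
2. Sound-soft, sound-hard and penetrable parts may meet, cross or touch in any way.
3. The constants remain bounded when the geometry degenerates. Small features affect only the number of geometric layers, and do so logarithmically.

**The proof of Theorem 1.4: frequency splitting along flows.** Fourier cut-offs in $x$ ignore the singular set, and $H^2$ regularity fails. We instead construct $d$ commuting flows by bi-Lipschitz maps that preserve the scatterer and depend analytically on time. We measure frequency along these flows.

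The flows have bounded speed, so their high frequencies are small in $\mathcal H^*$. The iteration of Melenk and Sauter then reduces the problem to low-frequency data. For such data, the transported solution solves a linear differential equation in $L^2$ with holomorphic coefficients. This gives $k$-explicit anisotropic analytic regularity without any analysis of singular functions. The flows give no decay near the cell boundaries, so we prove a small algebraic rate there separately.

The geometry rests on Valette's regular systems of hypersurfaces [V1, V2] and on the preparation theorem [P, LR]. Analytic charts on logarithmic scales appear in [Y, BN]. Deforming an equation along a flow goes back to [AC], and our argument near edges is Widman's hole filling [W].

**Limitations and possible extensions.** The theorem concerns the meshes of §1.3, whose element maps are adapted to the scatterer. It says nothing about arbitrary triangulations. Our constants are not explicit in the complexity of the family, and we do not treat quadrature or conditioning. It would be interesting to know whether other element maps can remove the dependence on $r_*$.

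### 1.6 Organization of the paper

Section 2 constructs the grid and the flows. Section 3 splits the solution operator. Section 4 treats the solution near the cell boundaries, and Section 5 proves Theorem 1.4. The appendices contain a lemma on separate analyticity, the polynomial approximation result, and a Sobolev inequality.

## 2 Coordinates and flows adapted to the scatterer

### 2.1 Notation and results on definable sets

All definable objects depend definably on $\mu$, which we suppress. We split $\mathcal M$ into finitely many definable pieces when needed, and we decrease $r_*$ finitely many times. The positive constants $c,C,\gamma$ may change from line to line. They are independent of $\mu,k,h,p,\kappa,\delta$, and $\kappa$ is always assumed small. We write $\mathcal N_r(E)$ for the $r$-neighbourhood of $E$.

We use the basic theory in [DM]. We also use that $\operatorname{vol}\mathcal N_r(E)\le Cr^3$ for $r\le1$ when $E$ is definable, of bounded diameter and of codimension at least three [YC]. In addition, we need the following three results.

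**(D1) Power behaviour** [Mi]. Let $f(\mu,r)>0$ be definable for $0<r<1$. On each piece of $\mathcal M$ there is $\beta\in\mathbb Q$ with the following property. For each $\eta>0$ there is a definable $r_*(\mu)>0$ such that $r^{\beta+\eta}\le f\le r^{\beta-\eta}$ for $r\le r_*(\mu)$.

**(D2) Preparation** [P, LR]. Let $f(x',\tau)$ be definable on $\mathbb R^l\times\mathbb R$. There is a finite definable partition of $\mathbb R^l$, and over each piece there are finitely many definable functions $\alpha_1<\alpha_2<\cdots$, such that on each band $\mathcal C$ cut out by their graphs,
$$f=b_0(x')|\tau-\theta(x')|^{q_0}U(\psi),\qquad \psi=\big(b_i(x')|\tau-\theta(x')|^{q_i}\big)_{1\le i\le N}. \tag{2.1}$$
Here the $b_i$ and $\theta$ are definable, $q_i\in\mathbb Q$, and $\tau\ne\theta$ on $\mathcal C$. The map $\psi$ is bounded on $\mathcal C$, and $U$ is analytic and nonzero near the closure of $\psi(\mathcal C)$. We always include $\mu$ among the variables $x'$, so the resulting constants are uniform.

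**(D3) Regular systems** [V2, Definition 4.2 and Theorem 4.4]. Let $W\subset\mathbb R^d$ be definable and nowhere dense. On each piece of $\mathcal M$ there are unit vectors $\lambda_0,\dots,\lambda_{m-1}$ and closed definable sets $E_0\subset\dots\subset E_m$ with $W\subset\bigcup_i\partial E_i$. For each $i<m$, both $E_i$ and $E_{i+1}$ are subgraphs, in the direction $\lambda_i$, of $C$-Lipschitz functions on $\lambda_i^\perp$.

### 2.2 Construction of the grid

On an open cell, let $\hat y_j$ be the fractional part of $y_j$. The *logarithmic coordinates* $s_j=\log(\hat y_j/(1-\hat y_j))$ identify the cell with $\mathbb R^d$.

**Definition 2.1 (Regular and tame functions).** Let $f$ be analytic on each open cell.

- It is *regular* if, for all $j$ and $s$, the function $t\mapsto f(s+te_j)$ extends holomorphically to $|t|<c$ with modulus at most $C$.
- It is *tame* if, on each open cell, either $f\equiv0$, or $f$ has no zeros and $f(s+te_j)/f(s)$ has such an extension for all $j$ and $s$.

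By the Schwarz lemma, these extensions are $f(s)+O(|t|)$ and $1+O(|t|)$ respectively. Bounded tame functions are regular. So are sums and products of regular functions, and reciprocals of regular functions that are bounded away from zero.

**Theorem 2.2 (Adapted grid).** *Let a bounded definable set $E\subset\mathbb R^d$, finitely many definable sets, and finitely many definable real functions on $\mathbb R^d$ be given. There are a definable homeomorphism $H$ of $\mathbb R^d$ and a Lipschitz grid such that:*

1. *the $m_j$ and the Lipschitz constants of $H^{\pm1}$ and $\xi^j_i$ are at most $C$, and $H^{-1}(\overline E)\subset\operatorname{int}\Psi(Q)$;*
2. *the preimage under $H$ of each given set meets $\Psi(Q)$ in a union of cells;*
3. *the $\ell^j_i$ are tame, and so is $f\circ H$ for each given function $f$;*
4. *the entries of $DH$ and $\nabla\xi^j_i$ are regular.*

*Proof.* We use induction on $d$; the case $d=0$ is trivial.

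*Step 1: an isotropic estimate.* Apply (D2) to each given $f$ a total of $d$ times, once with each $x_j$ as the last variable. Let $W$ be the union of the boundaries of the resulting bands, of the sets $\{f=0\}$, of the given sets, and of an open ball $B\supset\overline E$. Then $W$ is closed and nowhere dense.

Let $r=\operatorname{dist}(x,W)>0$ and suppose that $f(x)\neq0$. The ball $B(x,r)$ lies in one band of the $j$-th preparation, so $|x_j-\theta|\ge r$. Replace $x_j$ by $x_j+t$, with $t\in\mathbb C$ and $|t|\le cr$. This multiplies each power in (2.1) by $1+O(|t|/r)$. Hence $f(x+te_j)/f(x)$ is holomorphic and bounded. The same holds at all points of $B(x,cr)$, so Lemma A.1(i) gives
$$f/f(x)\text{ is holomorphic and bounded by }C\text{ on the complex ball }B(x,c\operatorname{dist}(x,W)). \tag{2.2}$$

*Step 2: straightening $W$.* Apply (D3). Let $\gamma_0:\mathbb R^{d-1}\to\partial E_0$ be the graph parametrisation. Define $\ell_i\ge0$ and $\gamma_{i+1}$ by
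$$\gamma_{i+1}=\gamma_i+\ell_i\lambda_i\in\partial E_{i+1}.$$
Projection along $\lambda_i$ is bi-Lipschitz on $\partial E_i$ and on $\partial E_{i+1}$. Hence each $\gamma_i$ is bi-Lipschitz onto $\partial E_i$, and each $\ell_i$ is Lipschitz. Put $\xi_0=0$, $\xi_{i+1}=\xi_i+\ell_i$, and
$$H_0(x',x_d)=\gamma_i(x')+(x_d-\xi_i(x'))\lambda_i\qquad\text{for }\xi_i(x')\le x_d\le\xi_{i+1}(x').$$
Use the first formula also below $\xi_0$, and the last also above $\xi_m$.

Since the $E_i$ are nested, $H_0$ is a homeomorphism. It is bi-Lipschitz on each of finitely many definable pieces, and hence globally. The set $H_0^{-1}(W)$ lies in the graphs of the $\xi_i$. The two unbounded regions below $\xi_0$ and above $\xi_m$ are connected and avoid $H_0^{-1}(\partial B)$. So $H_0^{-1}(B)$ lies between $\xi_0$ and $\xi_m$.

*Step 3: the induction hypothesis.* For each $f$ and $i$, apply (D2) to
$$g(x',\tau)=f\Big(\gamma_i(x')+\frac\tau{1+\tau}\ell_i(x')\lambda_i\Big),\qquad\tau>0.$$
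Now apply the theorem in $\mathbb R^{d-1}$, with the projection of $H_0^{-1}(\overline E)$ as the bounded set and with the following data.

- The functions are $\ell_i$, $\xi_i$, the components of $\gamma_i$, their first derivatives, and all the functions $\alpha_l,b_l,\theta$ from the preparations of the $g$'s. Each is set to zero where undefined.
- The sets are $\{\ell_i=0\}$, the base pieces of those preparations, and the preimages of the given sets under $\gamma_i$ and $\gamma_i+\frac12\ell_i\lambda_i$.

This yields a map $H'$ and a grid in $\mathbb R^{d-1}$. Put $H=H_0\circ(H'\times\mathrm{id})$ and $\xi^d_i=\xi_i\circ H'$.

Property 1 is clear. An open vertical segment between consecutive graphs avoids $H_0^{-1}(W)$, and this gives property 2. Between consecutive graphs, $DH_0$ depends only on $x'$ and is built from $D\gamma_i$, $\nabla\xi_i$ and $\lambda_i$. The chain rule therefore gives property 4. The $\ell^j_i$ are tame by construction.

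*Step 4: $f\circ H$ is tame.* An open cell is connected and avoids $H^{-1}(W)$. So $f\circ H$ is analytic on it, and is either identically zero or nowhere zero. Assume the latter. On the cell,
$$\operatorname{dist}(H(x),W)\ge c\,\ell^d_i\,\hat y_d(1-\hat y_d),$$
and $H$ is affine in $x_d$. Thus (2.2) gives the required extension in $s_d$.

Now fix $j<d$ and a point $s$. For real $t$ and $\zeta$ put
$$G(t,\zeta)=(f\circ H)(s+te_j+\zeta e_d).$$
The last variable of $g$ at this point is $\tau=e^{s_d+\zeta}$. Only boundedly many values $\alpha_l$ and $\theta$ lie over the base point. So there is an interval $I\subset[0,1]$ of length $c$ such that, for $\zeta\in I$ and each such value $\alpha$,
$$|\tau-\alpha|\ge c\max\{\tau,|\alpha|\}.$$
By Step 3, moving the base point by $te_j$ multiplies each of $\alpha_l,b_l,\theta$ by a holomorphic factor $1+O(|t|)$. Therefore, for $\zeta\in I$ and small real $t$, the point stays in the same band. Formula (2.1) then extends $G(\cdot,\zeta)$ to $|t|<c$, with modulus at most $C|G(0,\zeta)|\le C|G(0,0)|$.

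For each small real $t$, the extension in $s_d$ now shows that $G(t,\cdot)$ is holomorphic near $[0,1]$, with modulus at most $C|G(0,0)|$. Lemma A.1(ii) gives the required extension of $G(\cdot,0)$. ∎

### 2.3 The flows

Apply Theorem 2.2 with $E=\Omega$, the sets $\Omega$ and $\Gamma_D$, and the real and imaginary parts of the $G_i$. Pull (1.1) back by $H$. This replaces $A$ by $|\det DH|\,DH^{-1}(A\circ H)DH^{-T}$ and $n$ by $|\det DH|\,n\circ H$. It changes all norms and $\rho(k)$ by bounded factors, and leaves the Galerkin method unchanged.

*From now on we work with the pulled-back problem.* Thus $\Omega$ and $\Gamma_D$ are unions of cells, and the coefficients are finite sums $\sum(F_i\circ H)\tilde G_i$ with $\tilde G_i$ regular.

On an open cell in $\Omega$, let $w_j$ be the width $\ell^j_i$ of its band at level $j$. Since $\Omega$ has bounded diameter, $w_j\le C$. Differentiating the definition of $\Psi$ gives
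$$dx_j=w_j\,dy_j+\big((1-\hat y_j)\nabla\xi^j_i+\hat y_j\nabla\xi^j_{i+1}\big)\cdot dx_{<j}.$$
Hence $D\Psi=\mathsf L\operatorname{diag}(w_1,\dots,w_d)$, where $\mathsf L$ is unit lower triangular and $\mathsf L^{\pm1}$ is regular. On $\mathcal H$, the $H^1_k$ norm is therefore equivalent to the cellwise norm
$$\|v\|_*^2=\sum_{\text{open cells in }\Omega}\int\Big(|v|^2+k^{-2}\sum_jw_j^{-2}|\partial_{y_j}v|^2\Big)w_1\cdots w_d\,dy. \tag{2.3}$$

Let $X=1/\sigma'$, so that $X\le\min\{h,\kappa y(1-y)\}$. Let $\varphi_t$ be the flow of $X$ on $[0,1]$, repeated on each unit interval. Let $\Phi^j_t$ be the map that applies $\varphi_t$ to $y_j$, and let $Y_j$ be its generator.

**Lemma 2.3.** *The maps $\Phi_t=\Phi^j_t$ are homeomorphisms of $\Psi(Q)$ that preserve every cell, and $v\mapsto v\circ\Phi_t$ is an automorphism of $\mathcal H$. On the open cells in $\Omega$ we have $|Y_j|\le Ch$. The following quantities extend holomorphically to $|t|\le c/\kappa$ and satisfy, for regular $f$,*
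$$\varphi_t'=1+O(\kappa|t|),\quad D\Phi_t=I+O(\kappa|t|),\quad f\circ\Phi_t=f+O(\kappa|t|),\quad H\circ\Phi_t=H+O(h|t|).$$

*Proof.* Each cell is parametrised by $y_T$, so $\Phi_t$ is well defined and preserves cells. It is continuous because $\Psi$ is a quotient map.

In the logarithmic coordinate, the flow is
$$\dot s=\frac{\kappa h}{h+\kappa/(4\cosh^2(s/2))}.$$
The right side is holomorphic and bounded by $\kappa$ for $|\operatorname{Im}s|<1$. So $s(t)$ is holomorphic for $|t|\le c/\kappa$, with $s(t)-s=O(\kappa|t|)$ and $\partial_ss(t)=1+O(\kappa|t|)$. This proves the first and third estimates. The second follows from
$$D\Phi_t=(\mathsf L\circ\Phi_t)\operatorname{diag}\Big(\frac{w_l\circ\Phi_t}{w_l}\Big)\operatorname{diag}(1,\dots,\varphi_t',\dots,1)\,\mathsf L^{-1}$$
and the tameness of the $w_l$. The last estimate follows from $Y_j=X(\hat y_j)w_j\mathsf Le_j$, from $X\circ\varphi_t=\varphi_t'X$, and from $\partial_t(H\circ\Phi_t)=(DH\,Y_j)\circ\Phi_t$.

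Almost every line leaves the open cells at only finitely many points of $\Omega$. Hence, for real $t$, the maps $\Phi_{\pm t}$ are locally Lipschitz on $\Omega$, with bounded derivative. They preserve $\Gamma_D$, so they act on $\mathcal H$. ∎

## 3 High- and low-frequency parts of the solution operator

In this section we assume that $\rho=\rho(k)<\infty$ and $hk\le\kappa p$. We also make the following assumption, which holds by Lemma 2.3 when the original coefficients are definable.

**Assumption 3.1.** For each $j$, the functions $A\circ\Phi^j_t$ and $n\circ\Phi^j_t$ extend holomorphically to $|t|\le\kappa^{-1/2}$, where they differ from $A$ and $n$ by $O(\kappa^{1/2})$.

Let $C_G=\|n\|_\infty+1$. The form $a_k+C_G\langle\cdot,\cdot\rangle$ is coercive on $\mathcal H$, uniformly in $k$. Let $\mathcal B$ be its solution operator. From $\mathcal R=\mathcal B+C_G\mathcal B^2+C_G^2\mathcal B\mathcal R\mathcal B$ we get
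$$\|\mathcal R\|_{\mathcal H^*\to\mathcal H}\le C(1+\rho). \tag{3.1}$$

On each open cell use the coordinates $\sigma_j=\sigma(\hat y_j)$, and write $dx=\mathcal J\,d\sigma$. The map $v\mapsto\mathcal J^{1/2}v$ identifies $L^2$ of the cell unitarily with $L^2(\mathbb R^d)$. Let $\Pi_{\rm low}$ act on each cell as the Fourier projection onto $[-\Lambda,\Lambda]^d$, where
$$\Lambda=\kappa^{1/2}p.$$

**Lemma 3.2 (High frequencies).** *The operator $\mathcal R_{\rm high}=\mathcal B(I-\Pi_{\rm low})$ satisfies $\|\mathcal R_{\rm high}\|_{L^2\to H^1_k}\le C\kappa^{1/2}$. On $L^2(\Omega)$,*
$$\mathcal R=(\mathcal R_{\rm high}+\mathcal R\Pi_{\rm low})(I-C_G\mathcal R_{\rm high})^{-1}.$$

*Proof.* By Lemma 2.3, $\partial_{\sigma_j}\log\mathcal J=O(\kappa)$. Also $\partial_{\sigma_j}v=Y_j\cdot\nabla v$. Plancherel's theorem gives
$$\|(I-\Pi_{\rm low})v\|_{L^2}\le C\Lambda^{-1}(hk+\kappa)\|v\|_{H^1_k}\le C\kappa^{1/2}\|v\|_{H^1_k}.$$
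By duality, $\|I-\Pi_{\rm low}\|_{L^2\to\mathcal H^*}\le C\kappa^{1/2}$, which proves the bound. Applying the operator of $a_k$ to $\mathcal R_{\rm high}+\mathcal R\Pi_{\rm low}$ gives $I-C_G\mathcal R_{\rm high}$. This is invertible on $L^2$ for small $\kappa$. ∎

**Lemma 3.3 (Low frequencies).** *Let $f=\Pi_{\rm low}f$ and $u=\mathcal Rf$. For each $j$, the function $u_t=u\circ\Phi^j_t$ extends holomorphically to $|t|\le\kappa^{-1/2}$ with values in $\mathcal H$, and*
$$\|u_t\|_{H^1_k}\le C^p(1+\rho)\|f\|_{L^2}.$$

*Proof.* Let $J_t=\det D\Phi_t$. For real $t$, the function $u_t$ solves (1.1) with the data
$$A_t=J_t\,D\Phi_t^{-1}(A\circ\Phi_t)D\Phi_t^{-T},\qquad n_t=J_t\,n\circ\Phi_t,\qquad f_t=J_t\,f\circ\Phi_t.$$
The coefficients extend holomorphically to $|t|\le\kappa^{-1/2}$, where they are within $O(\kappa^{1/2})$ of $A$ and $n$. So the corresponding coercive solution operators $\mathcal B_t$ are holomorphic and uniformly bounded.

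The function $J_t^{-1/2}f_t$ corresponds to a translate of the band-limited function $\mathcal J^{1/2}f$. Hence $f_t$ is holomorphic, with $\|f_t\|_{L^2}\le Ce^{\Lambda|t|}\|f\|_{L^2}$.

For real $t$ we have $u_t=\mathcal B_t(f_t+C_Gu_t)$ and $\partial_tu_t=Y_j\cdot\nabla u_t$. Therefore
$$\partial_tu_t=Y_j\cdot\nabla\mathcal B_t\,(f_t+C_Gu_t)\qquad\text{in }L^2(\Omega).$$
The operators $Y_j\cdot\nabla\mathcal B_t$ are holomorphic and bounded on $L^2$, with norm at most $Chk\le C\Lambda$. This linear equation thus has a unique holomorphic solution in the disc with initial value $u$, and it extends $u_t$. By Gronwall's inequality,
$$\|u_t\|_{L^2}\le Ce^{C\Lambda|t|}\big(\|u\|_{L^2}+\|f\|_{L^2}\big).$$
Since $\Lambda|t|\le p$, the formula $u_t=\mathcal B_t(f_t+C_Gu_t)$ completes the proof. ∎

## 4 Approximation near the cell boundaries

**Definition 4.1 (Flat function).** A function $v\in\mathcal H$ is *$\delta$-flat* if, on every open cell in $\Omega$ and for every $j$, we have $\partial_{y_j}v=0$ where $\operatorname{dist}(y_j,\mathbb Z)<\delta$.

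**Theorem 4.2.** *Let $A$ be bounded and measurable and satisfy (1.2). Let $u\in\mathcal H$ and $g\in L^2(\Omega)$ satisfy*
$$\int_\Omega A\nabla u\cdot\nabla\bar v=\int_\Omega g\bar v\qquad\text{for all }v\in\mathcal H. \tag{4.1}$$
*For each $\delta\le r_*$ there is a $\delta$-flat $v$ with $\|u-v\|_{H^1}\le C\delta^\gamma(\|u\|_{H^1}+\|g\|_{L^2})$.*

The norms in this section are not weighted by $k$. We normalise so that $\|u\|_{H^1}+\|g\|_{L^2}\le1$. By Lemma C.1, there is $q>2$ with
$$\|u\|_{L^q}\le r_*^{-1}. \tag{4.2}$$

### 4.1 Charts near cells of codimension one and two

Let $\Sigma_m$ be the union of the cells in $\overline\Omega$ of codimension at least $m$. We enlarge $\Sigma_3$ slightly below. Fix a cell $S\subset\overline\Omega$ of codimension $m\in\{1,2\}$, parametrised by $y_T$. The set
$$S_r=\{x\in S:\operatorname{dist}(x,\Sigma_{m+1})\ge r\}$$
is compact. By (D1), for $r\le r_*$ we can choose $R_0=r^C$ such that, for all $x_0\in S_r$, the ball $B(x_0,R_0)$ lies in $\Psi(Q)$ and meets only cells whose closures contain $S$. In particular, every wall that meets this ball contains $S$.

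For $l\in T$, put $z_l=w_l(x_0)(y_l-y_l(x_0))$. For each $j\notin T$, fix a wall $\xi^j$ containing $S$ and put $\nu_j=x_j-\xi^j(x_{<j})$. For $l\in T$ the width $w_l$ is Lipschitz and $w_l(x_0)\ge R_0$. So the triangular map $x\mapsto(z,\nu)$ is uniformly bi-Lipschitz on $B(x_0,cR_0)$. On this ball, for $l\in T$, the coordinate $s_l$ varies by $O(1)$ and $\operatorname{dist}(y_l,\mathbb Z)\ge cR_0$.

If $m=1$, the only wall in the ball is $\nu=0$, and we put $\varrho=|\nu|$.

If $m=2$, let $i<j$ be the indices not in $T$. The walls in the ball are $\nu_i=0$ and finitely many Lipschitz graphs $\nu_j=\psi_l(z,\nu_i)$ with $\psi_l(z,0)=0$. Choose a uniform $C_1$ with $|\psi_l|\le\frac12C_1|\nu_i|$, and put
$$\varrho=\max\{|\nu_i|,|\nu_j|/C_1\}.$$
The walls and the surfaces $|\nu_j|=C_1|\nu_i|$ divide $\{\varrho>0\}$ into a cyclic sequence of boundedly many *sectors*.

In a sector, fixing $(z,\varrho)$ gives a segment of length $\omega(z,\varrho)\le C\varrho$. We parametrise this segment affinely by $\theta\in[0,1]$. The Euclidean metric is then comparable to
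$$|dz|^2+d\varrho^2+\omega^2d\theta^2.$$
Either $\omega\asymp\varrho$, or $\omega$ is one of the widths $\ell^j_l$.

In the second case, $\omega(0,\cdot)$ is definable, positive, and tends to zero at zero. It is therefore increasing on an interval $(0,R'(x_0))$, where $R'$ is a positive definable function on $S$. We add the closures of the discontinuity sets of these functions $R'$ to $\Sigma_3$. The set $\Sigma_3$ still has codimension at least three. By (D1), we may now assume that $R'\ge R_0$ on $S_r$.

In both codimensions, we work in the box $\{|z|<R,\ \varrho<R\}$ with $R=cR_0$. For $m=2$, the logarithmic coordinate $s_i$ equals $\pm\log(|\nu_i|/w_i)+O(1)$ in this box, and $w_i$ varies by a bounded factor. So tameness and monotonicity give
$$\omega(z,\varrho)\le C\omega(z',\varrho')\qquad\text{whenever }\varrho\le2\varrho'. \tag{4.3}$$

### 4.2 Averaging and a gain in regularity

For $\tau\le R/2$ let
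$$U_\tau=\Omega\cap\{|z|<R,\ \varrho<\tau\},\qquad A_\tau=U_{2\tau}\setminus U_\tau.$$
Let $\chi=\chi(\varrho/\tau)$ be a Lipschitz cut-off equal to $1$ for $\varrho\le\tau$ and to $0$ for $\varrho\ge2\tau$.

Given $v\in\mathcal H$, we define a function $v^\natural$ that depends only on $z$ on each of certain pieces $D$.

- If $m=1$, the pieces are the components of $U_R$. Set $v^\natural=0$ if $S\subset\Gamma_D$. Otherwise let $v^\natural(z)$ be the mean of $v$ over $\tau<\varrho<2\tau$ on one side of $S$ that lies in $D$.
- If $m=2$, the pieces are the components of $U_R\setminus S$, and each is a chain of consecutive sectors. Set $v^\natural=0$ if a wall at an end of the chain lies in $\Gamma_D$. Otherwise choose the sector in $D$ with the largest $\omega(0,\tau)$. Let $v^\natural(z)$ be the mean of $v$ over $(\varrho,\theta)\in(\tau,2\tau)\times(0,1)$ in that sector.

**Lemma 4.3.** *Let $\phi(z)$ be Lipschitz and supported in $|z|<R$. Then $\phi\chi v^\natural\in\mathcal H$. For $2\le b<\infty$, the following estimates hold on almost every slice $\{z=\mathrm{const}\}$:*
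$$\|v^\natural\|_{L^b(U_{2\tau})}\le C\|v\|_{L^b(A_\tau)},\qquad\|\nabla v^\natural\|_{L^b(U_{2\tau})}\le C\|\nabla v\|_{L^b(A_\tau)}, \tag{4.4}$$
$$\|v-v^\natural\|_{L^2(A_\tau)}\le C\tau\|\nabla v\|_{L^2(A_\tau)}. \tag{4.5}$$
*When $m=1$, the last norm in (4.5) is taken over $U_{2\tau}$ instead.*

*Proof.* The case $m=1$ follows from Jensen's inequality and the one-dimensional Poincaré inequality. Let $m=2$. Let $\omega_l$ be the values $\omega(0,\tau)$ for the sectors of $D$, and let $\omega_*$ be their maximum. By (4.3), the slice of $D\cap U_{2\tau}$ has area at most $C\tau\omega_*$. This is comparable to the area over which we average, so Jensen's inequality gives (4.4).

For fixed $z$ and $\varrho\in(\tau,2\tau)$, the oscillation of $v$ along the chain satisfies
$$(\operatorname{osc}v)^2\le C\sum_l\omega_l^2\int|\nabla v|^2d\theta\le C\omega_*\sum_l\omega_l\int|\nabla v|^2d\theta.$$
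Multiply by the total length, which is at most $C\omega_*\le C\tau$, and integrate in $\varrho$. If an end of the chain lies in $\Gamma_D$, then $v$ has zero trace there, and (4.5) follows. Otherwise we add the Poincaré inequality in $\varrho$ on the widest sector.

Finally, let $\zeta(\varrho)$ be a logarithmic cut-off vanishing near $\varrho=0$. Then $\zeta\phi\chi v^\natural$ lies in $H^1(\Omega)$ and vanishes near $\Gamma_D$. We can let $\zeta\to1$ with $\int|\zeta'|^2\varrho\,d\varrho\to0$. Since $\omega\le C\varrho$, these functions converge in $H^1$ to $\phi\chi v^\natural$. ∎

**Lemma 4.4.** *After decreasing $q>2$, the following hold for $r\le r_*$.*

1. *$\|u\|_{W^{1,q}(\Omega\setminus\mathcal N_r(\Sigma_2))}\le r^{-C}$.*
2. *In each chart with $m=2$, $\|u\|_{H^1(U_\tau\cap\{|z|<R/2\})}\le r^{-C}\tau^\gamma$.*

*Proof.* (1) Cover the set by $r^{-C}$ balls of radius $r^C$, each either interior to $\Omega$ or contained in a chart with $m=1$. In such a chart, each component of $\Omega$ is a box or a half-box. On a half-box we reflect $u$ oddly or evenly. Now apply Meyers' estimate for bounded measurable coefficients [Me], in its form for systems [Gi, Chapter V]. The exponent is uniform because the charts are uniformly bi-Lipschitz.

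(2) Let $\phi=1$ for $|z|<R/2$, with $|\nabla\phi|\le C/R$, and put $E(\tau)=\int_{U_\tau}\phi^2|\nabla u|^2$. Test (4.1) with $\phi^2\chi^2(u-u^\natural)$. By (1.2), (4.4) and (4.5),
$$E(\tau)\le C\big(E(2\tau)-E(\tau)\big)+CR^{-2}\|u\|_{L^2(U_{2\tau})}^2+C\|u\|_{L^2(U_{2\tau})}.$$
By (4.2) and Hölder's inequality, $\|u\|_{L^2(U_{2\tau})}\le Cr^{-1}\tau^\gamma$. Hence
$$E(\tau)\le\frac C{C+1}E(2\tau)+r^{-C}\tau^\gamma.$$
Iterating from $\tau=R/2$ proves the claim. ∎

### 4.3 Proof of Theorem 4.2

We modify $u$ first near $\Sigma_3$, then near $\Sigma_2$, and then near $\Sigma_1$.

*Step 1: codimension at least three.* Test (4.1) with $\psi(|u|)u$, where $\psi(t)=\min\{\max\{t,1\},N\}^\beta$. Since $t\psi'\le\beta\psi$, the ellipticity (1.2) absorbs the term containing $\psi'$ when $\beta>0$ is small. Take also $2+2\beta\le q$ and let $N\to\infty$. By (4.2),
$$\int_\Omega|u|^\beta|\nabla u|^2\le Cr_*^{-C}.$$
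So the truncation $u_\lambda=u\min\{1,\lambda/|u|\}\in\mathcal H$ satisfies $\|u-u_\lambda\|_{H^1}\le Cr_*^{-C}\lambda^{-\gamma}$.

Let $\zeta$ equal $1$ on $\mathcal N_{4r}(\Sigma_3)$ and $0$ outside $\mathcal N_{8r}(\Sigma_3)$, with $|\nabla\zeta|\le 1/r$. Then $\|\zeta\|_{H^1}^2\le Cr$. Testing (4.1) with $\zeta^2u_\lambda$ gives
$$\|\zeta u_\lambda\|_{H^1}^2\le C\big(\lambda r^{1/2}+\lambda^2r+\|u-u_\lambda\|_{H^1}\big).$$
Take $\lambda=r^{-1/4}$ and $v_1=(1-\zeta)u_\lambda$. After decreasing $r_*$, we have for $r\le r_*$
$$\|u-v_1\|_{H^1}\le Cr^\gamma,\qquad|v_1|+|\nabla v_1|\le Cr^{-1}(|u|+|\nabla u|),\qquad v_1=0\text{ on }\mathcal N_{4r}(\Sigma_3).$$

*Step 2: codimension two.* For each cell $S\subset\overline\Omega$ of codimension two, cover $S_r$ by at most $r^{-C}$ charts. Choose Lipschitz functions $0\le\phi_\alpha\le1$ of $y_T$, supported in the sets $|z|<R/2$ of these charts, with $|\nabla\phi_\alpha|\le r^{-C}$ and $\sum\phi_\alpha=1$ on $S_r$. Let $v_1^{\natural,\alpha}$ be the average in the chart $\alpha$, and define
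$$v_2=v_1-\sum_S\sum_\alpha\phi_\alpha\chi(\varrho/\tau)\big(v_1-v_1^{\natural,\alpha}\big). \tag{4.6}$$
Take $\tau$ to be a sufficiently high fixed power of $r$. Then the corrections belonging to different cells $S$ have disjoint supports. By Lemmas 4.3 and 4.4(2), $v_2\in\mathcal H$ and
$$\|v_1-v_2\|_{H^1}\le r^{-C}\tau^\gamma\le r.$$

On $\mathcal N_{3r}(\Sigma_3)$ we have $v_2=0$. At the remaining points within $r_2:=c\tau$ of $\Sigma_2$ we have $v_2=\sum\phi_\alpha v_1^{\natural,\alpha}$. On each open cell this is a function of $y_T$ alone, and the coordinates $y_T$ are at least $cR$ away from the integers. Thus
$$\partial_{y_l}v_2=0\quad\text{at points of }\mathcal N_{r_2}(\Sigma_2)\text{ where }\operatorname{dist}(y_l,\mathbb Z)<r_2. \tag{4.7}$$
Moreover, $v_2$ involves only values of $v_1$ outside $\mathcal N_{c\tau}(\Sigma_2)$. So Lemma 4.4(1) and (4.4) give $\|v_2\|_{W^{1,q}(\Omega)}\le r_2^{-C}$.

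*Step 3: codimension one.* Define $v_3$ from $v_2$ by the formula (4.6), now using the cells $S$ of codimension one, the sets $S_{r_2/2}$, and a new scale $\tau'$. Take $\tau'$ to be a sufficiently high fixed power of $r_2$. By Lemma 4.3 and Hölder's inequality, $v_3\in\mathcal H$ and
$$\|v_2-v_3\|_{H^1}\le r_2^{-C}(\tau')^{1/2-1/q}\le r.$$

The corrections vanish on $\mathcal N_{3r_2/4}(\Sigma_2)$. Indeed, by (4.7), $v_2$ is independent of $\nu$ there on each side of $S$ for $\varrho<2\tau'$. It has no jump if $S\subset\Omega$, and it has zero trace if $S\subset\Gamma_D$. Hence it equals its average.

Put $\delta=c\tau'$, and consider a point of an open cell with $\operatorname{dist}(y_l,\mathbb Z)<\delta$. If it lies in $\mathcal N_{3r_2/4}(\Sigma_2)$, then $\partial_{y_l}v_3=\partial_{y_l}v_2=0$ by (4.7). Otherwise, rounding $y_l$ to an integer moves the point by at most $C\delta$, onto $S_{r_2/2}$ for a cell $S$ of codimension one with $l\notin T$. Near the original point we then have $v_3=\sum\phi_\alpha v_2^{\natural,\alpha}$, which is independent of $y_l$.

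So $v_3$ is $\delta$-flat and $\|u-v_3\|_{H^1}\le Cr^\gamma$. Since $\delta$ is a constant times a fixed power of $r$, the theorem follows after decreasing $r_*$. ∎

## 5 Proof of Theorem 1.4

Let $\Pi_h$ be the $H^1_k$-orthogonal projection onto $V^p_{\mathcal T}$.

**Theorem 5.1 (Approximability of the solution operator).** *Suppose that Assumption 3.1 holds, that $\rho<\infty$, that $hk\le\kappa p$, and that $4\delta\le r_*$. Then*
$$\|(I-\Pi_h)\mathcal R\|_{L^2\to H^1_k}\le C\kappa^{1/2}+C(1+\rho)\Big[(C\kappa^{1/2})^p+p^Ck^2\delta^\gamma\Big]. \tag{5.1}$$
*The same bound holds for $\mathcal R^*$.*

*Proof.* By Lemma 3.2, it suffices to approximate $u=\mathcal Rf$ with $f=\Pi_{\rm low}f$ and $\|f\|_{L^2}\le1$. This function satisfies (4.1) with $g=k^2(f+nu)$. By (3.1),
$$\|u\|_{H^1}+\|g\|_{L^2}\le Ck^2(1+\rho).$$
Theorem 4.2 gives a $4\delta$-flat $v$ with $\|u-v\|_{H^1_k}\le Ck^2(1+\rho)\delta^\gamma$. By Lemma 3.3, Theorem B.1 applies with $M_0=C^p(1+\rho)$, and this proves (5.1). The adjoint problem has the same form, with coefficients $A^*$ and $\bar n$. ∎

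*Proof of Theorem 1.4.* We first replace the smooth factors in (1.3) by entire functions. Let $\tau=(\kappa/k)^{1/2}$. Let $F_{i,\tau}$ be the convolution of $F_i$ with $\tau^{-d}\phi(\cdot/\tau)$, where $\hat\phi\in C_c^\infty$ equals $1$ near zero. Then $\|F_i-F_{i,\tau}\|_\infty\le C_N\tau^N$ for every $N$. Also, $\nabla F_{i,\tau}$ is uniformly bounded on each strip $|\operatorname{Im}z|\le C\tau$.

For $|t|\le\kappa^{-1/2}$, Lemma 2.3 and (1.6) give
$$|H\circ\Phi^j_t-H|\le Ch\kappa^{-1/2}\le C\kappa^{1/2}p/k\le C\tau.$$
So the coefficients built from the $F_{i,\tau}$ satisfy Assumption 3.1.

The modified form differs from $a_k$ by at most $C_N\tau^N$ in norm. Take $N\ge4M+1$. By (1.5), (3.1) and a Neumann series, the modified problem has a solution operator $\mathcal R_\tau$ with
$$\|\mathcal R-\mathcal R_\tau\|_{\mathcal H^*\to\mathcal H}\le C_N\tau^N(1+\rho)^2\le C\kappa^{1/2}.$$
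Apply Theorem 5.1 to $\mathcal R_\tau$. Since $p\ge1+\varepsilon\log k$, we have $(C\kappa^{1/2})^p\le C\kappa^{1/2}k^{-M}$ when $\kappa_0$ is small. The last term in (5.1) is at most $C\kappa^{1/2}$ when $C_0$ is large. Therefore
$$\|(I-\Pi_h)\mathcal R\|_{L^2\to H^1_k}+\|(I-\Pi_h)\mathcal R^*\|_{L^2\to H^1_k}\le C\kappa^{1/2}. \tag{5.2}$$

The form $a_k$ is bounded and satisfies a Gårding inequality, with uniform constants. For such forms, the Schatz argument ([Sc, Sa]; see also [GMS, Appendix A]) gives existence, uniqueness and uniform quasioptimality of $u_h$ once the second norm in (5.2) is below a fixed threshold. This holds for small $\kappa_0$. The bound on the first norm in (5.2) then gives the last assertion of the theorem. ∎

## Appendix A. Separately analytic functions

The following lemma is a version of Bernstein's classical theorem. Call a function on $[-1,1]$ *$r$-good* if it extends holomorphically to the $r$-neighbourhood of this interval with modulus at most $1$.

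**Lemma A.1.** *Let $G$ be continuous on $[-1,1]^l$. The constants below depend only on $r$ and $l$.*

*(i) Suppose that $G$ is $r$-good in each variable, for all real values of the others. Then $G$ extends holomorphically to the $c$-neighbourhood of the cube, with modulus at most $C$.*

*(ii) Let $l=2$. Suppose that $G(t,\cdot)$ is $r$-good for all $t$, and that $G(\cdot,\zeta)$ is $r$-good for all $\zeta$ in an interval of length $r$. Then $G(\cdot,\zeta)/C$ is $c$-good for every $\zeta\in[-1,1]$.*

*Proof.* The $j$-th Chebyshev coefficient of an $r$-good function is at most $2e^{-cj}$. Conversely, exponential decay of the coefficients gives a bounded holomorphic extension.

In (i), the coefficient with multi-index $\alpha$ is at most $Ce^{-c\alpha_i}$ for each $i$, and hence at most $Ce^{-c|\alpha|/l}$.

In (ii), the $j$-th coefficient of $G(\cdot,\zeta)$ is holomorphic in $\zeta$ and bounded by $2$ on the $r$-neighbourhood of $[-1,1]$. On the given interval it is at most $2e^{-cj}$. By the two-constants theorem, it is at most $2e^{-c'j}$ on $[-1,1]$. ∎

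## Appendix B. Polynomial approximation on the graded grid

**Theorem B.1.** *Let $u\in\mathcal H$. Suppose that, for each $j$, the map $t\mapsto u\circ\Phi^j_t\in\mathcal H$ extends holomorphically to $|t|\le\kappa^{-1/2}$ with $H^1_k$ norm at most $M_0$. If $v$ is $4\delta$-flat, then*
$$\min_{w\in V^p_{\mathcal T}}\|u-w\|_{H^1_k}\le(C\kappa^{1/2})^pM_0+Cp^C\|u-v\|_{H^1_k}.$$

*Proof. Step 1: a one-dimensional operator.* Consider the infinite mesh of $(0,1)$ with nodes $\sigma^{-1}(\mathbb Z)$. For an interval $e$ of this mesh, let $\tilde e$ be its union with its left neighbour. Then $|e|\asymp|\tilde e|\asymp X$ on $\tilde e$.

On each $e$, project orthogonally onto polynomials of degree at most $p$, using the weight $1-x^2$ transplanted from $(-1,1)$. Add a linear function that vanishes at the right end of $e$, chosen so that the value at the left end agrees with the projection on the left neighbour. Call the resulting operator $\mathcal I$.

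The function $\mathcal IF$ is a continuous piecewise polynomial. It equals $F$ on $e$ if $F$ is a polynomial of degree at most $p$ on $\tilde e$. The integral kernel of $\mathcal I$ is locally Lipschitz on $(0,1)^2$, because the weight vanishes at the nodes. Polynomial inverse inequalities give
$$\|\mathcal IF\|_{L^2(e)}+|e|\,\|(\mathcal IF)'\|_{L^2(e)}\le Cp^C\|F\|_{L^2(\tilde e)}.$$
Subtracting a constant from $F$ then gives $\|(\mathcal IF)'\|_{L^2(e)}\le Cp^C\|F'\|_{L^2(\tilde e)}$.

Let $\mathcal I_j$ act as $\mathcal I$ in the variable $\hat y_j$ on each open cell in $\Omega$. It commutes with $\partial_{y_l}$ for $l\ne j$. By tameness, the weights in (2.3) vary by a bounded factor as $\hat y_j$ ranges over $\tilde e$. Hence $\mathcal I_j$ has norm at most $Cp^C$ with respect to $\|\cdot\|_*$.

*Step 2: conformity.* Let $v\in\mathcal H$ be $4\delta$-flat in the variable $y_j$. Then $\mathcal I_jv=v$ where $\operatorname{dist}(y_j,\mathbb Z)<2\delta$. We claim that $\mathcal I_jv\in\mathcal H$.

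Let $D$ equal $\mathcal I_jv-v$ on one band of level $j$, and zero elsewhere. Since $\mathcal I$ reproduces constants, on this band
$$D(x)=\int_{-2}^1\mathcal K(\hat y_j,t)\big(v(\Phi^j_tx)-v(x)\big)\,dt.$$
Here $\mathcal K$ is Lipschitz, and by flatness we may take it to be compactly supported in $\hat y_j\in(0,1)$.

Let $\zeta_\eta=\min\{1,(w_j/\eta-1)_+\}$. The function $\zeta_\eta\mathcal K(\hat y_j,t)$, extended by zero outside the band, is Lipschitz in $x$. So Lemma 2.3 gives $\zeta_\eta D\in\mathcal H$.

Next, $|\partial_{y_j}v|\le Cw_j|\nabla v|$, so Step 1 and the Poincaré inequality give $D/w_j\in L^2$. Also $|\nabla\zeta_\eta|\le C/w_j$, and $\nabla\zeta_\eta$ is supported where $w_j\le2\eta$. Hence $\|\zeta_\eta D-D\|_*\to0$ as $\eta\to0$. Thus $D\in\mathcal H$, which proves the claim.

The operator $\mathcal I_j$ preserves flatness and polynomial structure in the other variables. Therefore $w=\mathcal I_1\cdots\mathcal I_dv$ belongs to $V^p_{\mathcal T}$.

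*Step 3: the error for $u$.* Fix $j$. Let $F$ be $u$ or one of the $\partial_{y_l}u$, and let $\|\cdot\|$ be the corresponding weighted norm in (2.3). Then $F\circ\Phi^j_t$ is one of
$$u\circ\Phi^j_t,\qquad\partial_{y_l}(u\circ\Phi^j_t)\quad(l\neq j),\qquad\partial_{y_j}(u\circ\Phi^j_t)/\varphi_t'.$$
By Cauchy's estimates, $F\circ\Phi^j_t=\sum_iF_it^i$ with $\|F_i\|\le CM_0\kappa^{i/2}$.

Translating $y=\hat y_j$ by $\zeta X(y)$ amounts to flowing for the time
$$t(y,\zeta)=\sigma(y+\zeta X(y))-\sigma(y).$$
This time is holomorphic in $\zeta$ and is $O(|\zeta|)$ for $|\zeta|\le c/\kappa$. The function $X^p\partial_{y_j}^pF/p!$ is the coefficient of $\zeta^p$ in $\sum_iF_i\,t(y,\zeta)^i$. Cauchy's estimate on $|\zeta|=c\kappa^{-1/2}$ gives
$$\|X^p\partial_{y_j}^pF\|\le CM_0\,p!\,(C\kappa^{1/2})^p.$$

On each $\tilde e$, Taylor's formula gives a polynomial $P$ in $y_j$ of degree less than $p$ with
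$$\|F-P\|_{L^2(\tilde e)}\le\frac{|\tilde e|^p}{p!}\|\partial_{y_j}^pF\|_{L^2(\tilde e)}.$$
We now use that $\mathcal I$ is stable and reproduces polynomials of degree $p$. When $F=\partial_{y_j}u$, we subtract a primitive of $P$ from $u$. Summing over the intervals gives
$$\|(I-\mathcal I_j)u\|_*\le(C\kappa^{1/2})^pM_0.$$
The theorem follows from this bound, Step 1, and the identity
$$u-w=\sum_j\mathcal I_1\cdots\mathcal I_{j-1}(I-\mathcal I_j)u+\mathcal I_1\cdots\mathcal I_d(u-v).\qquad∎$$

## Appendix C. A Sobolev inequality for subanalytic families

Inequalities of this kind on a fixed subanalytic domain go back to [BM]. We need an exponent that is independent of $\mu$.

**Lemma C.1.** *There is $q>2$ such that, after decreasing $r_*$, we have $\|u\|_{L^q(\Omega)}\le r_*^{-1}\|u\|_{H^1(\Omega)}$ for all $u\in H^1(\Omega)$.*

*Proof.* Work on one open cell in logarithmic coordinates, and write $dx=J\,ds$. Then $J=\prod_jw_j\hat y_j(1-\hat y_j)$, so
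$$|\nabla_s\log J|\le C,\qquad J\le Ce^{-\sum|s_j|},\qquad|\partial_{s_j}u|\le Ce^{-|s_j|}|\nabla u|.$$
Let $B_s$ be the unit cube centred at $s$. All norms on $B_s$ are taken with respect to $dx$.

For $\omega\in\mathbb Q^d\setminus\{0\}$, let $m(\omega)$ be the smallest nonzero $|\omega_j|$. Fix a small $c_0>0$. The balls $B(\omega,c_0m(\omega))$ cover the unit sphere, since a unit vector can be approximated by rational vectors with the same zero entries. Choose a finite subcover.

For each $\omega$ in the subcover, $J(\tau\omega)$ is a definable function of $e^{-\tau}$. Write $m=m(\omega)$. By (D1) and the upper bound on $J$, there is $\beta\ge m$ with
$$J(\tau\omega)=e^{-\beta\tau+O(c_0m\tau)}\qquad\text{for }\tau\ge\log(1/r_*).$$

Let $N=|s|\ge2\log(1/r_*)$, and write $s=N\omega+s'$ with $|s'|\le c_0mN$. On $B_{\tau\omega+s'}$, for $N/2\le\tau\le N$, we have
$$J=e^{-\beta\tau+O(c_0mN+1)},\qquad|\omega\cdot\nabla_su|\le Ce^{-mN/2+c_0mN}|\nabla u|.$$
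Integrating in the direction $\omega$ from $\tau=N/2$ to $\tau=N$ gives, for $c_0$ small,
$$\|u\|_{L^2(B_s)}\le Ce^{Cc_0mN}\big(e^{-\beta N/4}+Ne^{-mN/2}\big)\|u\|_{H^1(\Omega)}\le Ce^{-\gamma N}\|u\|_{H^1(\Omega)}.$$

We may assume that $r_*\le J(0)$. For a fixed $q_0>2$ and all $s$, the Sobolev inequality on the unit cube gives
$$\|u\|_{L^{q_0}(B_s)}\le Cr_*^{-1}e^{C|s|}\|u\|_{H^1(\Omega)}.$$
Interpolate between the last two bounds, with $q>2$ close to $2$, and sum over $s\in\mathbb Z^d$. The cubes with $|s|\ge2\log(1/r_*)$ contribute a convergent geometric series. The others contribute at most $Cr_*^{-C}\|u\|_{H^1}$. Summing over the cells and decreasing $r_*$ completes the proof. ∎
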